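\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{{\cal C}}
\newcommand{\GG}{{\cal G}}
\newcommand{\LL}{{\cal L}}
\newcommand{\NN}{{\cal N}}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\proof}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{\bf The stable norm of a two-torus:\\ corners versus analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mather and Bangert located the corners of the stable norm of a Riemannian two-torus: they lie in the rational directions which are not foliated by shortest closed geodesics. On an open cone without corners the norm is therefore $C^1$. We determine its true regularity there: for every $C^\infty$ metric it is real-analytic. Over such a cone the geodesic flow has a first integral which is analytic in the momenta. Likewise, the effective hamiltonian of a $C^\infty$ natural system on the two-torus is real-analytic, above the maximum of the potential, on every open set where its level curves contain no segment. No smallness, arithmetic or analyticity assumption is made. The proof constructs periodic complex solutions of the eikonal equation and recovers the real ones by Schwarz reflection.
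\end{abstract}

\noindent MSC (2020): {\tt 53C22}, {\tt 37J35}, {\tt 37J51}, {\tt 35F21}, {\tt 35J70}.

\section{Introduction}

The lengths of the shortest closed geodesics of a Riemannian two-torus, one for each homology class, define a norm on the plane, the stable norm. For the metric of revolution $a(x)(dx^2+dy^2)$ on $\R^2/\mathbb Z^2$, the unit circle of the dual norm contains the arc
\begin{equation}\label{rev}
s\ \mapsto\ \Big(\int_0^1\sqrt{a(x)-s^2}\,dx,\ s\Big),\qquad s^2<\min a .
\end{equation}
This arc is analytic even when $a$ is not. One might attribute this to the separation of variables. We will show that it holds for every smooth metric, as soon as corners are absent.

First order regularity has been understood since the work of Mather \cite{Ma} and Bangert \cite{Ba2}; see \cite{BIK} for higher dimensions. The norm is differentiable in every irrational direction. It is differentiable in a rational direction exactly when the shortest closed geodesics of that direction foliate the torus. If there is no corner at all, the metric is flat by Hopf's theorem \cite{Ho}.

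When corners are absent only from an open cone, part of the phase space is continuously foliated by invariant Lipschitz tori. This is called $C^0$-integrability \cite{MS}, and the problem is to know how much regularity it forces. In this setting Arnaud \cite{Ar} proved that a generic torus is $C^1$. Arcostanzo, Arnaud, Bolle and Zavidovique \cite{AABZ} found smooth KAM tori near the rational ones. For twist maps, Arnaud and Zavidovique \cite{AZ} showed that the foliation is H\"older and has a $C^1$ generating function. Complex extensions of Mather's minimal action were obtained by Carminati, Marmi, Sauzin and Sorrentino \cite{CMSS}, for analytic standard-like maps close to the integrable one.

Analyticity cannot follow from convexity of the hamiltonian alone: any smooth, strongly convex norm is the stable norm of a translation invariant Finsler metric. What we use is that the Riemannian eikonal equation makes sense for complex momenta. Its complex solutions, and their reduction to one degenerate elliptic equation, were studied in planar domains by Magnanini and Talenti \cite{MT}. They are holomorphic curves in the twistor space of LeBrun and Mason \cite{LM} and of Bohr and Paternain \cite{BP}, although we will not need that language. Our main step is to prove that periodic complex solutions cannot degenerate near a cone without corners.

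The two Theorems are stated in Section 2. Section 3 collects the properties of real and complex solutions, and Section 4 constructs the complex ones. Theorem 1 is proved in Section 5 and Theorem 2 in Section 6. Liouville metrics serve as an illustration in Section 7, and Section 8 says what remains open.

\section{The results}

We use isothermal coordinates:
\begin{equation}
M=\R^2/\Gamma,\qquad g=e^{2u}\big((dx^1)^2+(dx^2)^2\big),\qquad u\in C^\infty(M).
\end{equation}
Thus $H_1(M,\R)=\R^2$, and the class $[\alpha]$ of a closed $1$-form is a linear form on $\R^2$. The stable norm $\|\cdot\|$ is the norm whose value at $h\in\Gamma$ is the least length of a closed curve in the class $h$. A {\em corner} is a non-zero vector at which it is not differentiable. A geodesic is {\em minimal} if its lift to $\R^2$ minimizes length between any two of its points. Cones do not contain the origin.

\begin{theorem}
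Let $g$ be a $C^\infty$ metric on the two-torus, and let $\CC$ be an open cone which contains no corner.

{\rm (a)} The stable norm is real-analytic on $\CC$, and its unit circle has non-zero curvature there.

{\rm (b)} For each direction $\om$ of $\CC$ there is a $C^\infty$ unit vector field $v_\om$ on $M$ whose integral curves are minimal geodesics of asymptotic direction $\om$. These fields fill an open invariant subset $U$ of the unit tangent bundle. The first integral $I(v_\om(x))=\arg\om$ is $C^\infty$ on $U$, and on each fibre it is real-analytic with non-zero derivative. If $g$ is real-analytic, so is $I$.
\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item For every smooth metric, the set of non-zero vectors at which the stable norm fails to be analytic is therefore exactly the closure of the set of corners.
\item If $\CC$ is connected, the lengths of the shortest closed geodesics in any open subcone determine their lengths in all of $\CC$.
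\item A convex arc which is $C^1$ but not analytic never occurs in the unit circle of the stable norm of a smooth metric.
\end{enumerate}

For a natural system $H=\frac12|p|_g^2+V(x)$, the effective hamiltonian, or Mather's $\alpha$-function, is the convex function \cite{CIPP}
\begin{equation}
\overline H(P)=\inf_{\varphi\in C^\infty(M)}\ \max_{x\in M}\,H(x,P+d\varphi(x)).
\end{equation}

\begin{theorem}
Let $g$ and $V$ be $C^\infty$. Let $\Omega\subset\{\overline H>\max V\}$ be an open set which contains no line segment on which $\overline H$ is constant. Then $\overline H$ is real-analytic on $\Omega$.
\end{theorem}

From Aubry--Mather theory we only need the following facts \cite{He,Ba1,Ma,Ba2}.
\begin{itemize}
\item[(F1)] The unit ball of the stable norm is strictly convex.
\item[(F2)] A shortest closed geodesic in a non-zero class is minimal.
\item[(F3)] If the stable norm is differentiable at a primitive $h\in\Gamma$, the shortest closed geodesics in the class $h$ foliate $M$.
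\end{itemize}

\section{Real and complex solutions of the eikonal equation}

Theorem 1 is local in the direction, so we take $\CC$ convex, of angle less than $\pi$. We fix a relatively closed convex cone $\CC'\subset\CC$ in $\R^2\setminus\{0\}$ with non-empty interior, and we put
\[
\CC'_\delta=\{\om\in\CC':\ |\om|\le\delta\}.
\]
In view of Theorem 2 we let $g=e^{2u}|dx|^2$ range over a family $\GG$ which is compact in the $C^\infty$ topology, with $\Gamma$ fixed, and we assume that no member of $\GG$ has a corner in $\CC$. For Theorem 1 the family has one element.

We write $K$ for the Gauss curvature and $|D|$ for the area of a set $D$. The differential of the stable norm at $\om\in\CC$ is denoted by $p(\om)$. It is the only element $q$ of the dual unit ball with $\pr q\om=\|\om\|$, and so it depends continuously on $(g,\om)$. The class of a closed form of length at most $1$ lies in the dual unit ball.

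\subsection{The real solutions}

The next statement is essentially known \cite{Ba2,MS}. We prove the version that we need.

\begin{prop}\label{real}
For $\om\in\CC$ there is exactly one closed $L^\infty$ form $\ell_\om$ of class $p(\om)$ with $|\ell_\om|\le1$. It is Lipschitz, has unit length, and depends continuously on $(g,\om)$ in the uniform topology. It is smooth if the direction $\om$ is rational.

The integral curves of the dual field $v_\om$, called leaves, are minimal geodesics, and their lifts satisfy $c(t)/t\to\om/\|\om\|$ as $t\to\pm\infty$. If $U_g=\{v_\om(x):\ x\in M,\ \om\in\CC\}$, the condition $v\in U_g$ is open in the pair formed by $g$ and the unit vector $v$.
\end{prop}

\proof Let $h\in\CC$ be a primitive lattice vector, and let $v_h$ be the unit field tangent to the foliation (F3). By (F2), $x+h$ is not a cut point of $x$, so $v_h(x)=\exp_x^{-1}(x+h)/\|h\|$ is smooth. Its integral curves are geodesics, hence the dual form $\ell_h$ is closed. Its period over $h$ is $\|h\|$, so its class is $p(h)$. Along the closed leaves, $k=\dv v_h$ solves $\dot k+k^2+K=0$. Looking at the extrema of $k$ we get $|\nabla v_h|^2=k^2\le\max|K|$.

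For any $\om\in\CC$ choose primitive vectors $h_j\in\CC$ whose distance to the ray $\R_+\om$ tends to $0$, with $h_j$ constant if $\om$ is rational. A subsequence of $\ell_{h_j}$ converges to a closed unit form $\ell_\om$ of class $p(\om)$, with the same Lipschitz bound.

Let $\ell$ be any closed form of class $p(\om)$ with $|\ell|\le1$, and let $A$ be a primitive of $\ell$ on $\R^2$. Along a leaf $c$ of $v_{h_j}$, the function $t-A(c(t))$ is non-decreasing. Over one period it increases by $\|h_j\|-\pr{p(\om)}{h_j}$, which tends to $0$. Hence $A$ grows at unit rate along every integral curve of $v_\om$, and $\ell=\ell_\om$. Uniqueness and the Lipschitz bound give the continuity in $(g,\om)$.

The leaves are calibrated by $\ell_\om$, so they are minimal geodesics. Any limit $h$ of $c(t)/t$ satisfies $\|h\|\le1$ and $\pr{p(\om)}h=1$, so $h=\om/\|\om\|$ by (F1). In particular the angle of $v_\om(x)$ is a continuous injective function of $\arg\om$. The intermediate value theorem now gives the last assertion. \qed

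\subsection{The differential system}

\begin{definition}
A phase is a smooth closed complex $1$-form $\si=\alpha+i\beta$ on $M$ such that
\[
g(\si,\si)=1,\qquad \alpha\wedge\beta>0,
\]
where $g$ is extended complex bilinearly. Its flux is the vector $\om\in\R^2$ such that $\int_Mq\wedge\beta=\pr{[q]}\om$ for every closed form $q$.
\end{definition}

The flux and the class $[\beta]$ determine each other linearly, and $\pr{[\beta]}\om=0$. We denote by $A$ and $B$ the primitives of $\alpha$ and $\beta$ on $\R^2$ which vanish at the origin.

The equation $g(\si,\si)=1$ says that $\alpha\perp\beta$ and $|\alpha|^2=1+|\beta|^2$. Therefore
\begin{equation}
\alpha=\cosh\tau\ e^1,\qquad\beta=\sinh\tau\ e^2,\qquad\tau>0,
\end{equation}
where $e^1=e^u(\cos\theta\,dx^1+\sin\theta\,dx^2)$ and $e^2=*e^1$. Equivalently
\begin{equation}\label{angle}
\si=e^u(\cos\vt\,dx^1+\sin\vt\,dx^2),\qquad\vt=\theta+i\tau .
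\end{equation}
Subscripts $1,2$ will denote components in this coframe, as in $df=f_1e^1+f_2e^2$. The connection form $\chi=d\theta+*du$ satisfies
\begin{equation}\label{struct}
de^1=\chi\wedge e^2,\qquad de^2=-\chi\wedge e^1,\qquad d\chi=-K\,e^1\wedge e^2.
\end{equation}
To the phase we attach an operator $\star$ on $1$-forms, with $\star^2=-1$, and an elliptic operator $\LL$:
\begin{equation}
\star e^1=\coth\tau\ e^2,\qquad\star e^2=-\tanh\tau\ e^1,\qquad d\star df=(\LL f)\,e^1\wedge e^2 .
\end{equation}
In terms of the dual frame, $\LL f=\dv(\coth\tau\,f_1e_1+\tanh\tau\,f_2e_2)$.

\begin{prop}\label{system}
Every phase satisfies
\begin{equation}\label{CR}
\chi_1=\tanh\tau\ \tau_2,\qquad\chi_2=-\coth\tau\ \tau_1,\qquad\LL\tau=K,
\end{equation}
as well as
\begin{equation}\label{eqB}
\NN(B)\equiv\dv\Big(\sqrt{1+|\nabla B|^2}\ \frac{\nabla B}{|\nabla B|}\Big)=0 .
\end{equation}
Equation (\ref{eqB}) is elliptic where $\nabla B\ne0$. Conversely, each smooth solution with periodic and nowhere vanishing differential comes from a phase.
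\end{prop}

\proof By (\ref{struct}), the first two relations in (\ref{CR}) are $d\alpha=0$ and $d\beta=0$. They read $\chi=-\star d\tau$, and applying $d$ gives the third. Since $\alpha=-\sqrt{1+|\beta|^2}\,*\!\beta/|\beta|$, equation (\ref{eqB}) is $d\alpha=0$, and the converse follows. The derivative of the map $\xi\mapsto\sqrt{1+|\xi|^2}\,\xi/|\xi|$, at a point where $|\xi|=\sinh\tau$, is symmetric with eigenvalues $\tanh\tau$ and $\coth\tau$. \qed

\begin{prop}\label{pos}
Let $\xi$ be the difference of two phases of the same metric, or a complex linear combination of first variations of one phase. If $\im[\xi]=0$, or if $\pr{[\xi]}h=0$ for some $h\in\R^2\setminus\{0\}$, then $\xi=0$.
\end{prop}

\proof By (\ref{angle}), at each point $\xi=\lambda\,e^u(-\sin\vt_0\,dx^1+\cos\vt_0\,dx^2)$ with $\lambda\in\mathbb C$ and $\tau_0=\im\vt_0>0$. For a difference, $\vt_0$ is the mean of the two angles. Hence
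\[
\re\xi\wedge\im\xi=|\lambda|^2\cosh\tau_0\sinh\tau_0\ e^1\wedge e^2.
\]
Under either hypothesis the classes of $\re\xi$ and $\im\xi$ are linearly dependent. So the integral of this form vanishes, and $\lambda=0$. \qed

\subsection{Estimates}

\begin{lemma}\label{area}
There is $c>0$, depending only on $\GG$, with the following property. If $k>0$, if $D$ is a connected component of $\{\tau>k\}$ or of $\{\tau<k\}$, and if $x\in D$, then
\[
|D|\ \ge\ \min\Big(\frac{|M|}2,\ c\,\Big|\int_k^{\tau(x)}\tanh t\,dt\Big|\Big).
\]
\end{lemma}

\proof Assume $|D|\le|M|/2$. For a regular value $t$ strictly between $k$ and $\tau(x)$, let $D_t$ be $D\cap\{\tau>t\}$ in the first case and $D\cap\{\tau<t\}$ in the second. It is non-empty, and $\tau=t$ on its boundary. Integrating $\LL\tau=K$ over $D_t$ gives
\begin{equation}\label{flux}
\tanh t\int_{\partial D_t}|\nabla\tau|\ \le\ \int_{D_t}|K|.
\end{equation}
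The isoperimetric inequality on $M$ and the Cauchy--Schwarz inequality give
\[
c_0\,|D_t|\ \le\ {\rm length}(\partial D_t)^2\ \le\ \int_{\partial D_t}|\nabla\tau|\ \int_{\partial D_t}|\nabla\tau|^{-1}.
\]
Hence $\int_{\partial D_t}|\nabla\tau|^{-1}\ge c\tanh t$, and the coarea formula ends the proof. \qed

\begin{prop}\label{equi}
The functions $\tau$ of all the phases are equicontinuous. Moreover $\max\tau\to0$ as the flux tends to $0$, uniformly on $\GG$.
\end{prop}

\proof Let $\tau(x')\ge\tau(x)+3\eps$ and put $k=\tau(x)+\eps$. By Lemma \ref{area}, the component of $\{\tau<k\}$ through $x$ and the component of $\{\tau>k+\eps\}$ through $x'$ have areas bounded below in terms of $\eps$. So neither is contained in the closed Euclidean disc of centre $x$ and of some small radius $R(\eps)$. If $|x-x'|<R$, both meet every circle of centre $x$ with radius between $|x-x'|$ and $R$. As in the Courant--Lebesgue lemma, this gives the first inequality in
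\[
\frac{\eps^2}{2\pi}\,\log\frac R{|x-x'|}\ \le\ \int_{\{k<\tau<k+\eps\}}|\nabla\tau|^2\ \le\ \eps\coth\eps\int_M|K| .
\]
The second follows from the coarea formula and from (\ref{flux}), written for the sets $\{\tau>t\}$. Thus $|x-x'|$ is bounded below in terms of $\eps$.

Next, we have
\[
\int_M\cosh\tau\sinh\tau=\pr{[\alpha]}\om\le C|\om|\int_M\cosh\tau\le C|\om|\int_M(1+\cosh\tau\sinh\tau).
\]
For small $\om$ this gives $\int_M\tau\le C'|\om|$. For each fixed $k>0$ the area of $\{\tau>k\}$ thus tends to $0$ with $\om$, and Lemma \ref{area} yields $\limsup\,(\max\tau)\le k$. \qed

\begin{prop}\label{small}
{\rm (a)} Let $g_n\to g$ in $\GG$, and let $\si_n$ be a phase of $g_n$ with flux $\om_n\in\CC'$. Assume that $\om_n\to0$ and $\om_n/|\om_n|\to\om$. Then $A_n$ converges locally uniformly to a primitive of $\ell_\om$, and $[\si_n]\to p(\om)$.

{\rm (b)} Fix $r>0$ such that geodesic segments of length $2r$ have no conjugate points, for all $g\in\GG$. There is $\delta>0$ such that, for every $g\in\GG$ and every phase with flux in $\CC'_\delta$, one has $\tau\le1$, and every geodesic segment $c$ of length $r$ with $\int_c\alpha\ge r-\delta$ is part of a leaf.
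\end{prop}

\proof (a) By Proposition \ref{equi}, $|dA_n|\to1$ uniformly. Any limit $A$ of a subsequence has a periodic differential with $|dA|\le1$. For the metric $g_n$ we have
\[
\pr{[\alpha_n]}{\om_n}=\int_M\cosh\tau_n\sinh\tau_n\ \ge\ \int_M\ell_{\om_n}\wedge\beta_n=\|\om_n\|.
\]
In the limit $\pr{[dA]}\om\ge\|\om\|$, so $[dA]=p(\om)$. By Proposition \ref{real}, $dA=\ell_\om$.

(b) The bound on $\tau$ comes from Proposition \ref{equi}. Suppose that the other assertion fails for a sequence $\delta_n\to0$. By (a), a subsequence of the segments converges to a segment $c$ of length $r$ with $\int_c\ell_\om\ge r$, for some $\om\in\CC'$. Then $\dot c=v_\om$, against the openness in Proposition \ref{real}. \qed

The numbers $r$ and $\delta$ are fixed from now on.

\section{Existence of the phases}

\subsection{Phases do not degenerate}

When $\tau$ is small, $1/\tau$ behaves like a subsolution of the Jacobi equation. In the absence of conjugate points a zero of $\tau$ must therefore spread along a whole leaf, and we will see that this is impossible.

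\begin{prop}\label{key}
Let $\si_n$ be phases of one metric $g\in\GG$, with fluxes $\om_n\in\CC'_\delta$ converging to $\om\ne0$. Then the numbers $m_n=\min\tau_n$ are bounded away from $0$.
\end{prop}

\proof Assume that $m_n\to0$ along a subsequence. By Proposition \ref{equi} we may also assume that $\tau_n\to\tau_\infty$ uniformly, and that $A_n\to A$ and $B_n\to B$ locally uniformly. The function $B-\pr\eta\cdot$ is periodic, where $\eta=\lim[\beta_n]$ is non-zero with kernel $\R\om$.

Let $S\R^2$ be the unit tangent bundle of the lifted metric. Let $X,Y,\partial_\theta$ be its frame dual to $e^1,e^2,\chi$, so that $X$ generates the geodesic flow. On $S\R^2\times\R$, with coordinates $(x,\theta,a)$, we set
\[
Z=X+\partial_a,\qquad j_n(x)=\big(x,\theta_n(x),A_n(x)\big).
\]
We take a half-relaxed limit, in the manner of Barles and Perthame \cite{BaP}. Define $w(z)$ as the largest limit of $m_n/\tau_n(x_n)$ along subsequences for which $j_n(x_n)\to z$, and put $w(z)=0$ if there is none. The function $w$ is upper semicontinuous, $0\le w\le1$, and it takes the value $1$. Furthermore
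\begin{equation}\label{supp}
w(x,\theta,a)>0\quad\Longrightarrow\quad\tau_\infty(x)=0\quad\mbox{and}\quad a=A(x).
\end{equation}

\medskip\noindent{\em Step 1. If $\psi$ is smooth and $we^{-\psi}$ has a positive local maximum at $z$, then}
\begin{equation}\label{jac}
Z^2\psi+(Z\psi)^2+K\ge0\qquad\mbox{\em at } z.
\end{equation}

Adding to $\psi$ the fourth power of the distance to $z$, we make the maximum strict on a closed ball. Along a subsequence realizing $w(z)$, let $x_n$ maximize $m_ne^{-\psi\circ j_n}/\tau_n$ on the preimage of this ball. Then $j_n(x_n)\to z$ and $\tau_n(x_n)\to0$. For large $n$ the function $\log\tau_n+\psi\circ j_n$ has a local minimum at $x_n$.

We drop the index $n$. We have $d(\psi\circ j)=Fe^1+Ge^2+R\chi$, where
\[
F=X\psi+\cosh\tau\ \partial_a\psi,\qquad G=Y\psi,\qquad R=\partial_\theta\psi
\]
are evaluated along $j$. Put $s_i=\tau_i/\tau$. By (\ref{CR}), the first order conditions at $x_n$ are
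\[
s_1+R\,\tau\tanh\tau\ s_2=-F,\qquad -R\,\tau\coth\tau\ s_1+s_2=-G .
\]
The determinant of this system is $1+R^2\tau^2$. Hence, at $x_n$,
\[
s_1=-Z\psi+O(\tau^2),\qquad s_2=O(1),\qquad\chi_1=O(\tau^2),\qquad\chi_2=O(1).
\]
Consequently $dF$, $dG$ and $dR$ are bounded at $x_n$, and $F_1=Z^2\psi+O(\tau^2)$.

Since $\star\chi=d\tau$, we have the identity
\[
\star d(\psi\circ j)=F\,\frac{\cosh\tau}{\sinh^2\tau}\,\beta-G\,\frac{\sinh\tau}{\cosh^2\tau}\,\alpha+R\,d\tau .
\]
The forms $\alpha$, $\beta$ and $d\tau$ are closed, so no second derivative of the phase appears when we apply $d$. At $x_n$ the last two terms contribute $O(1)$, and we obtain
\[
\tau\,\LL(\psi\circ j)=\tau\coth\tau\ F_1+F\,s_1\,\tau^2(1-2\coth^2\tau)+O(\tau)=Z^2\psi+2(Z\psi)^2+o(1).
\]
On the other hand $\LL\tau=K$ gives
\[
\tau\,\LL\log\tau=K-\tau\coth\tau\ s_1^2-\tau\tanh\tau\ s_2^2=K-(Z\psi)^2+o(1).
\]
At a local minimum the sum of the left hand sides is non-negative, which proves (\ref{jac}).

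\medskip\noindent{\em Step 2. The function $\tau_\infty$ vanishes on a complete leaf of $v_\om$.}

Let $z(t)$ be an orbit of $Z$ with $w(z(0))=1$, and let $c$ be the geodesic below it. Let $t_-<0<t_+$, and suppose that $c$ has no conjugate points on $[t_-,t_+]$. We claim that $w$ cannot vanish at both points $z(t_\pm)$.

Suppose that it does. On $[t_-,t_+]$ the Jacobi equation has a positive solution. Increasing $K$ slightly in that equation, we get $\phi>0$ with $\ddot\phi+K\phi<0$. The orbit is embedded, since $a$ increases along it. Take a flow box $\{t_-\le t\le t_+,\ |\xi|\le\eps\}$ around it, in which $Z=\partial_t$, and put $\psi=\log\phi(t)+N|\xi|^2$. If $\eps$ is small, then $\ddot\phi+K\phi<0$ in the box, and on its two ends $we^{-\psi}$ is smaller than at $z(0)$, for all $N\ge0$. If $N$ is large, the same holds on the lateral boundary. So $we^{-\psi}$ has a positive interior maximum, where $Z^2\psi+(Z\psi)^2+K=\ddot\phi/\phi+K<0$. This contradicts Step 1 and proves the claim.

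It follows first that $w>0$ on $z([0,r])$ or on $z([-r,0])$. By (\ref{supp}), $A$ increases by $r$ along the corresponding segment of $c$. Proposition \ref{small}(b), applied to $\si_n$ for large $n$, shows that $c$ is a leaf of $v_{\om'}$ for some $\om'\in\CC$. Being minimal, $c$ has no conjugate points at all. The claim now shows that $w>0$ on a half-orbit, so $\tau_\infty=0$ on a half of $c$.

The limit set of this half-leaf in $M$ contains a complete leaf of $v_{\om'}$, on which $\tau_\infty=0$. From now on $c$ denotes a lift of that leaf. Since $|dB|\le\sinh\tau_\infty$, the function $B$ is constant on $c$. Thus $c$ stays in a strip parallel to $\om$, and $\om'$ has the direction of $\om$.

\medskip
We subtract a constant from $B$ so that $B=0$ on $c$. The uniform continuity of $\tau_\infty$ gives, for the Euclidean distance,
\begin{equation}\label{flat}
\sup\{|B(x)|:\ {\rm dist}(x,c)\le d\}=o(d)\qquad(d\to0).
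\end{equation}

\medskip\noindent{\em Step 3. The direction $\om$ is not irrational.}

If it is, there are vectors $h=h'+h''\in\Gamma$, with $h'\in\R\om$ and $h''\perp\om$, for which $d=|h''|$ is positive and arbitrarily small. Consider the smallest closed strip parallel to $\om$ which contains $c$. The curve $c$ runs from one end of it to the other, so it separates the two open half-planes outside the strip. The connected set $c+h'$ comes arbitrarily close to both half-planes, hence its distance to $c$ is zero. So some point of $c+h$ lies within $2d$ of $c$. But on $c+h$ we have $|B|=|\pr\eta h|=|\eta|\,d$, which contradicts (\ref{flat}).

\medskip\noindent{\em Step 4. The direction $\om$ is not rational.}

If it is, let $h$ be the primitive vector of this direction. The flow of $v_h$ is a free smooth circle action, so its leaves are the fibres of a submersion $M\to\R/\mathbb Z$. Lift it to a function $b$ on $\R^2$ with $c=\{b=0\}$. Both $b$ and $B$ are $h$-periodic. We choose the sign of $b$, and then $b_0>0$, so that $B\ge1$ on $\{b=b_0\}$.

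Consider the Hopf barrier $\Phi=\eps(e^{Nb}-1)$. The unit normal $\nu=\nabla b/|\nabla b|$ is divergence free, because the leaves are geodesics. Hence
\[
\NN(\Phi)=\partial_\nu\sqrt{1+|\nabla\Phi|^2},\qquad\partial_\nu\log|\nabla\Phi|=N|\nabla b|+\partial_\nu\log|\nabla b| .
\]
We take $N$ so large that $\NN(\Phi)>0$ for all $\eps>0$, and then $\eps$ so small that $\Phi\le1$ on $\{b=b_0\}$.

Suppose that $B-\Phi$ is negative somewhere in $\{0\le b\le b_0\}$. By periodicity it has an interior minimum, at a point $x_0$. Then $B_n-\Phi+|x-x_0|^4$ has local minima at points $x_n\to x_0$, and ellipticity gives
\[
0=\NN(B_n)(x_n)\ \ge\ \NN\big(\Phi-|x-x_0|^4\big)(x_n)\ \longrightarrow\ \NN(\Phi)(x_0)>0 .
\]
This is absurd, so $B\ge\Phi\ge\eps Nb$ in the strip. Again (\ref{flat}) is contradicted, and the Proposition follows. \qed

\subsection{The continuity method}

\begin{prop}\label{start}
Each $g\in\GG$ has a phase with flux in $\CC'_\delta$.
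\end{prop}

\proof Let $h$ be a primitive vector interior to $\CC'$. Let $v=v_h$, and let $b$ be a leaf function as in Step 4, with the sign now chosen so that $\ell_h\wedge db>0$. We first look for real smooth closed forms $\gamma_k$ on $M$ such that the formal series $\sum\eps^k\gamma_k$ has unit length. With $\gamma_0=\ell_h$, the equations are
\begin{equation}\label{formal}
2\gamma_k(v)=-\sum_{0<j<k}g(\gamma_j,\gamma_{k-j}),\qquad k\ge1 .
\end{equation}
The flow of $v$ is a circle action. So (\ref{formal}) has a solution $\gamma_k={\rm const}\cdot\gamma_0+d\varphi$ as soon as the right hand side has the same mean on all the leaves.

We take $\gamma_1=f(b)\,db$, with $f>0$ periodic and such that $|\gamma_1|^2$ has mean $1$ on every leaf. This settles $k=1$ and makes the case $k=2$ solvable. For $k\ge3$, adding $\lambda(b)\gamma_1$ to $\gamma_{k-1}$ preserves the earlier equations, and changes the mean of the right hand side of (\ref{formal}) by $-2\lambda(b)$. So we can make this mean vanish, and the induction proceeds.

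For small $t>0$ put $\alpha_t+i\,dB_t=\sum_{k\le17}(it)^k\gamma_k$. This closed form satisfies the eikonal equation up to $O(t^{18})$, and $dB_t=t\gamma_1+O(t^3)$. Hence $\alpha_t$ differs from $-\sqrt{1+|dB_t|^2}\,*\!dB_t/|dB_t|$ by $O(t^{17})$, and $\NN(B_t)=O(t^{17})$, in every $C^k$ norm.

Consider the map $\varphi\mapsto\NN(B_t+t\varphi)$ from $H^4$ to $H^2$, on functions of zero mean. With $W=B_t/t+\varphi$, it equals
\[
\dv\Big(\sqrt{1+t^2|\nabla W|^2}\ \frac{\nabla W}{|\nabla W|}\Big),
\]
so it is bounded in $C^2$ on a fixed small ball, uniformly in $t$. Its derivative at $0$ is $\dv(a_t\nabla\,\cdot)$, where the symmetric matrix $a_t$ is bounded in every $C^k$ and satisfies $a_t\ge ct^2$. The energy estimate, applied four times, bounds the inverse from $H^2$ to $H^4$ by $Ct^{-8}$. As $17>2\cdot8$, the contraction principle gives a zero $\varphi=O(t^9)$, which is smooth by elliptic regularity.

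By Proposition \ref{system} we obtain a phase with $\beta=t\gamma_1+O(t^3)$. Its flux, divided by $t$, tends to a positive multiple of $h$. \qed

\begin{prop}\label{exist}
For every $g\in\GG$ and every $\om\in\CC'_\delta$ there is exactly one phase with flux $\om$. It depends smoothly on $\om$.
\end{prop}

\proof Uniqueness is part of Proposition \ref{pos}. Write $B=\pr\eta\cdot+\varphi$ with $\varphi$ periodic. At a phase, the linearization of (\ref{eqB}) in $\varphi$ is a uniformly elliptic operator in divergence form. It is an isomorphism between H\"older spaces of functions of zero mean. So the set of fluxes of phases is open, and the dependence is smooth.

Let fluxes of phases converge in $\CC'_\delta$. By Propositions \ref{small} and \ref{key}, $|\nabla B_n|$ stays in a compact subset of $(0,\infty)$. In non-divergence form, (\ref{eqB}) is then a uniformly elliptic equation in two variables, with bounded coefficients and right hand side. The $C^{1,\gamma}$ estimate for such equations \cite[Theorem 12.4]{GT} and the Schauder estimates give a subsequence converging smoothly to a phase.

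The set of fluxes is thus open and closed in the connected set $\CC'_\delta$. It is not empty, by Proposition \ref{start}. \qed

\section{Analyticity}

\subsection{The holomorphic family}

Fix $h_0\in\R^2$ such that $\pr{[\beta]}{h_0}>0$ whenever the flux lies in $\CC'$. Any non-zero vector outside $\pm\CC'$ will do, up to sign. For the phase $\si$ with flux $\om$ we put
\begin{equation}
\zeta(\om)=\pr{[\si]}{h_0}.
\end{equation}
Its imaginary part is linear in $\om$, and comparable to $|\om|$ on $\CC'$.

The function $\om\mapsto\pr{p(\om)}{h_0}$ separates the rays of $\CC'$. Indeed, for distinct rays, (F1) shows that $p(\om)-p(\om')$ is positive on $\om$ and negative on $\om'$. Its kernel thus meets $\CC'$ and cannot contain $h_0$.

Fix $g_0\in\GG$ and $\om_0$ interior to $\CC'$. Let $s_0$ be the value of $\pr{p(\om_0)}{h_0}$ for the metric $g_0$.

\begin{prop}\label{holo}
There is a disc $D\subset\mathbb C$ of centre $s_0$ such that each $g\in\GG$ close to $g_0$ has a family of closed forms $\si_\zeta$, $\zeta\in D$, of the shape (\ref{angle}), with the following properties.

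{\rm (a)} The family is continuous on $M\times D$, holomorphic in $\zeta$, and bounded independently of $g$.

{\rm (b)} For $\im\zeta>0$, $\si_\zeta$ is the unique phase such that $\pr{[\si_\zeta]}{h_0}=\zeta$.

{\rm (c)} For real $s\in D$, $\si_s=\ell_\om$, where $\om\in\CC'$ and $\pr{p(\om)}{h_0}=s$. Moreover $\partial_s\vt>0$.
\end{prop}

\proof By Proposition \ref{pos}, the map $\om\mapsto\zeta$ is injective and so is its differential. Let $\partial,\partial'$ be the two partial derivatives in $\om$. The form $(\partial'\zeta)\,\partial\si-(\partial\zeta)\,\partial'\si$ has a class which vanishes on $h_0$, so it is zero. This means that $\si(x)$ is a holomorphic function of $\zeta$.

If $D$ is small and $g$ is close to $g_0$, the image of the boundary of $\CC'_\delta$ misses $D$. Otherwise we would have $g_n\to g_0$ and boundary fluxes $\om_n$ with $\zeta(\om_n)\to s_0$. Then $\om_n\to0$ along the edges of $\CC'$, and by Proposition \ref{small}(a) $s_0$ would be the value of $\pr{p(\om)}{h_0}$ on an edge, which it is not.

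Let $D^+$ be the open upper half of $D$. The image of $\CC'_\delta$ is therefore open in $D^+$. It is closed there, because $\im\zeta$ is comparable to $|\om|$. It meets $D^+$, by Proposition \ref{small}(a) applied to small multiples of $\om_0$. So it contains $D^+$, which gives (b).

For each $x$, choose a holomorphic branch of $\vt(x,\cdot)$ on $D^+$. Its imaginary part lies in $(0,1]$ and tends to $0$ with $\im\zeta$, by Proposition \ref{equi}. The Schwarz reflection principle extends $\vt(x,\cdot)$ to $D$, with $|\im\vt|\le1$. Since $\im\vt>0$ on $D^+$, its derivative is positive on the real axis.

The forms $\si_\zeta$ are thus uniformly bounded, and continuous in $x$ for $\zeta\in D^+$. By Vitali's theorem they are continuous on $M\times D$. They are closed for non-real $\zeta$, hence for all $\zeta$ in the sense of distributions. As $\zeta\in D^+$ tends to a real $s$, the flux tends to $0$, and Proposition \ref{small}(a) identifies $\si_s$. \qed

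\subsection{The stable norm and the first integral}

Let $\GG=\{g\}$. By Proposition \ref{holo}, $P(s)=[\si_s]$ is a real-analytic parametrization of the dual unit circle near $p(\om_0)$. The derivatives of $\si_s$ are continuous closed forms, by Cauchy's formula. With primes for $\partial_s$, they are $\si'=\theta'e^2$ and $\si''=\theta''e^2-\theta'^2e^1$. Therefore
\begin{equation}
\int_MP'\wedge P''=\int_M\si'\wedge\si''=\int_M\theta'^{\,3}\,e^1\wedge e^2>0,
\end{equation}
so $P'$ and $P''$ are independent. Near $\om_0$ we have $\|\om\|=\pr{P(s)}\om$, where $s$ is determined by $\pr{P'(s)}\om=0$. By the implicit function theorem, $s$ is an analytic function of $\arg\om$ with non-zero derivative. Any $\om_0\in\CC$ is interior to some $\CC'$, so part (a) follows.

We turn to part (b). By Proposition \ref{real}, $U$ is open and invariant, and $I$ is a continuous first integral on it. Near the graph of $v_{\om_0}$, the function $I(x,\cdot)$ is the inverse of $s\mapsto\vt(x,s)$, followed by the analytic change of variable $s\mapsto\arg\om$. Now $\partial_s\vt$ is continuous and positive. So $I(x,\cdot)$ has non-zero derivative, and it extends holomorphically to a complex disc, with a radius and a bound independent of $x$.

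Take a leaf, and two short straight segments crossing it transversally at two nearby points. The neighbouring geodesics are smoothly parametrized by their intersections $(y,y')$ with these segments. When $y$ is fixed the geodesic moves in one fibre, and the same holds when $y'$ is fixed. Hence all the pure derivatives $\partial_y^kI$ and $\partial_{y'}^kI$ exist and are bounded. The operators $\partial_y^{2k}+\partial_{y'}^{2k}$ are elliptic, so $I$ is $C^\infty$. Its level sets, the graphs of the fields $v_\om$, are then smooth.

If $g$ is analytic, so is the chart $(y,y')$, and the pure derivatives of order $k$ are bounded by $C^{k+1}k!$. A function with such bounds is real-analytic, by Bernstein's theorem on separate analyticity \cite{Si}.

\medskip\noindent{\bf Theorem 1 is now established.}\qed

\section{Natural systems}

For $E>\max V$, let $g_E=2(E-V)g$ be the Jacobi metric. The dual of a stable norm is given by $\|P\|^*=\inf_\varphi\max|P+d\varphi|$ \cite{Fe}. It follows that $\{\overline H=E\}$ is the dual unit circle of $g_E$.

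Let $P_0\in\Omega$ and $E_0=\overline H(P_0)$, and let $\om_0$ be an outer normal to this curve at $P_0$. The subdifferential of the stable norm of $g_E$ at $\om$ is a point or a segment of $\{\overline H=E\}$. At $(E_0,\om_0)$ it contains $P_0$, so by hypothesis it equals $\{P_0\}$. By upper semicontinuity it lies in $\Omega$ for $(E,\om)$ close to $(E_0,\om_0)$, so it is again a point. Thus the metrics $g_E$, for $E$ in a small compact interval around $E_0$, form a family $\GG$ with a common cone $\CC$ around $\om_0$.

Proposition \ref{holo} provides a disc $D$, an open interval $J\ni E_0$, and a bounded map $P(\zeta,E)=[\si_\zeta]$ on $D\times J$ which is holomorphic in $\zeta$.

\begin{prop}
The map $P$ is real-analytic near $(s_0,E_0)$.
\end{prop}

\proof In terms of the Euclidean gradient and divergence, equation (\ref{eqB}) for $g_E$ reads
\[
\dv_0\Big(\sqrt{2(E-V)e^{2u}+|\nabla_0B|^2}\ \frac{\nabla_0B}{|\nabla_0B|}\Big)=0,\qquad B=\pr\eta\cdot+\varphi .
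\]
The square root and the inverse are analytic on the positive elements of the Banach algebra $C^{1,\gamma}(M)$. Near a phase, the left hand side is therefore a real-analytic map of $(E,\eta,\varphi)$, with $\varphi\in C^{2,\gamma}$, and with values in the functions of $C^\gamma$ with zero mean. By the analytic implicit function theorem, the class of the phase is real-analytic in $(\om,E)$.

The map $(\om,E)\mapsto(\zeta,E)$ is an injective local diffeomorphism, so $P$ is real-analytic on $D^+\times J$. Being holomorphic in $\zeta$, it is locally a convergent power series in $\zeta$ and $E$ there. Lemma \ref{cross} of Appendix A carries this property to $(s_0,E_0)$. \qed

For real $s$ we have
\begin{equation}\label{inv}
\overline H(P(s,E))=E,\qquad\pr{P(s,E)}{h_0}=s .
\end{equation}
Since $\overline H$ is locally Lipschitz, $P$ has a Lipschitz left inverse, and its differential is invertible. So $P$ is an analytic diffeomorphism onto a neighbourhood of $P_0$. By (\ref{inv}), $\overline H$ is a component of its inverse.

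\medskip\noindent{\bf Theorem 2 is now established.}\qed

\section{An example: Liouville metrics}

Let $g=(a(x)+b(y))(dx^2+dy^2)$ on $\R^2/\mathbb Z^2$, with $a$ and $b$ smooth, positive and non-constant. For $\im\lambda>0$, and with principal square roots, the form
\begin{equation}
\si=\sqrt{a(x)-\lambda}\ dx+\sqrt{b(y)+\lambda}\ dy
\end{equation}
is a phase. This family continues across the real interval $-\min b<\lambda<\min a$, as in Proposition \ref{holo}. There it gives the forms $\ell_\om$ for
\[
\om=\Big(\int_0^1\frac{dy}{\sqrt{b+\lambda}}\,,\ \int_0^1\frac{dx}{\sqrt{a-\lambda}}\Big),
\]
a direction which sweeps the open first quadrant. By symmetry, the stable norm is analytic off the axes.

The vertical direction is a corner, because at $\lambda=\min a$ both signs of the first square root give a supporting class. Now let $\lambda$ tend to a real value $\lambda_0$ between $\min a$ and $\max a$. The flux tends to a non-zero vertical vector, which is as small as we like if $\lambda_0$ is close to $\min a$. Yet $\tau\to0$ on the set $\{a\ge\lambda_0\}$. So Proposition \ref{key} fails in the direction of a corner.

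\section{Conclusion}

We end with the limits of these results.
\begin{itemize}
\item The regularity of the stable norm is settled on open sets of directions. We prove nothing new at a direction where corners accumulate.
\item We have not classified the metrics which have a cone without corners. Our phases have small flux. For a large flux, Step 2 of Proposition \ref{key} does not exclude that $\tau$ vanishes along a geodesic arc containing conjugate points.
\item The dimension two is used throughout. In higher dimensions the complex eikonal equation is no longer elliptic, and we do not know whether the analogue of Theorem 1 holds.
\end{itemize}

\appendix
\section{Appendix A}

The following is a simple case of the Bernstein--Siciak theorem \cite{Si}.

\begin{lemma}\label{cross}
Let $D$ be an open disc and $J\ni E_0$ an open interval. Let $f$ be bounded on $D\times J$ and holomorphic in the first variable. Suppose that, near one point $(\zeta_0,E_0)$, it is the restriction of a holomorphic function of two variables. Then the same holds near every point of $D\times\{E_0\}$.
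\end{lemma}

\proof After a M\"obius transformation, $D$ is the unit disc and $\zeta_0=0$. Write $f=\sum f_k(E)\,\zeta^k$. For some $\eps>0$ and $\rho\in(0,1)$, the coefficients $f_k$ are holomorphic on $|E-E_0|<\eps$ and bounded there by $C\rho^{-k}$. On the real diameter they are bounded by $C$. The two-constants theorem, on each half-disc, gives $|f_k(E)|\le C\rho^{-k\,m(E)}$, where $m(E)$ is the harmonic measure of the half-circle. Since $m(E)\to0$ as $E\to E_0$, the series converges normally near any point of $D\times\{E_0\}$. \qed

\end{document}
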